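# Gradient regularity for sign-changing solutions of Trudinger's equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuusi, Laleoglu, Siljander and Urbano proved that non-negative solutions of Trudinger's equation with respect to a doubling measure supporting a Poincaré inequality are Hölder continuous for $1<p\le2$. We prove that, for every $p>1$, solutions of arbitrary sign have a Hölder continuous spatial gradient whenever the measure has a positive Hölder continuous density. For sign-changing solutions, even the Lipschitz bound for Lebesgue measure appears to be new. The main tool is a maximum principle for the product $u_+(x,t)u_-(y,t)$, together with its equality case. For the full class of measures in the original theorem, where gradient bounds are false, we remove the sign condition.

## 1. Introduction

Let $1<p<\infty$ and $A(\xi)=|\xi|^{p-2}\xi$. A weak solution of Trudinger's equation with respect to a measure $\mu$ on $\mathbb R^n$ is a function $u\in L^p_{\rm loc}(I;H^{1,p}_{\rm loc}(\Omega;\mu))$ such that

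$$\iint\big(|u|^{p-2}u\,\zeta_t-A(\nabla u)\cdot\nabla\zeta\big)\,d\mu\,dt=0\tag{1.1}$$

for all test functions $\zeta$. We write $Q_r=B_r\times(-r^p,0]$.

### Previous results

* Kuusi, Laleoglu, Siljander and Urbano [KLSU] proved that **non-negative** solutions are Hölder continuous for $1<p\le2$. They assume that $\mu$ is non-trivial and doubling, supports a weak $(1,p)$-Poincaré inequality, and has the annular decay property. The case $p\ge2$ is in [KSU].
* For Lebesgue measure, Bögelein, Duzaar and Liao [BDL] proved Hölder continuity of **signed** solutions.
* For Lebesgue measure, Lindqvist, Parviainen and Siltakoski [LPS] proved Lipschitz continuity of **positive** solutions. In November 2026, Bögelein, Duzaar, Gianazza, Liao and Scheven [BDGLS2] proved Lipschitz and gradient Hölder estimates for **non-negative** solutions.

For signed solutions, higher integrability of the gradient is known in a range of $p$ [BDKS], but I know of no pointwise gradient bound when $p\ne2$. The proof in [BDGLS2] uses two facts: a non-negative solution vanishes identically up to some time and is positive afterwards, and its gradient decays at the zero set. Both fail already for $u=x_1$.

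### New results

Consider

$$\omega(x)\,\partial_t(|u|^{p-2}u)=\operatorname{div}\big(a(x,t)A(\nabla u)\big)\quad\text{in }Q_1,\tag{1.2}$$

where, for some $0<\sigma<1$ and $\Gamma\ge1$,

$$\Gamma^{-1}\le\omega,a\le\Gamma,\qquad|\omega(x)-\omega(y)|+|a(x,t)-a(y,s)|\le\Gamma(|x-y|+|t-s|)^\sigma.\tag{1.3}$$

For $a=\omega$ this is (1.1) with $d\mu=\omega\,dx$. As in [BDL], solutions of (1.2) are taken in $C(I;L^p_{\rm loc})\cap L^p_{\rm loc}(I;W^{1,p}_{\rm loc})$.

**Theorem 1.** *Let $n\ge1$ and $1<p<\infty$, and assume (1.3). There are $\alpha=\alpha(n,p,\sigma)>0$ and $C=C(n,p,\sigma,\Gamma)$ such that every bounded weak solution of (1.2), of arbitrary sign, satisfies*

$$\|\nabla u\|_{C^\alpha(B_{1/2}\times[-1/2,0])}\le C\sup_{Q_1}|u|.$$

Local boundedness is automatic, by [BDL, §1.4.2] and the change of variables in Lemma 2.1 below. For $\omega=a=1$, scaling gives

$$\sup_{Q_{R/2}}|\nabla u|+R^\alpha\sup_{Q_{R/2}\times Q_{R/2}}\frac{|\nabla u(x,t)-\nabla u(y,s)|}{(|x-y|+|t-s|^{1/p})^\alpha}\le\frac CR\sup_{Q_R}|u|.$$

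These are the estimates of [BDGLS2, Theorems 1.1 and 1.2] without the sign assumption. Letting $R\to\infty$ gives a Liouville theorem: a solution on $\mathbb R^n\times(-\infty,0]$ with $\sup_{Q_R}|u|=o(R^{1+\alpha})$ is affine in $x$, and hence independent of $t$.

The second result contains the Hölder continuity theorem of [KLSU].

**Theorem 2.** *Let $1<p\le2$ and let $\mu$ satisfy the hypotheses of [KLSU] listed above. There are $C,\gamma>0$, depending only on $n$, $p$ and the constants in those hypotheses, such that every bounded weak solution of (1.1) in $Q_R$, of arbitrary sign, satisfies*

$$\operatorname*{ess\,osc}_{Q_r}u\le C(r/R)^\gamma\operatorname*{ess\,sup}_{Q_R}|u|,\qquad0<r<R.$$

### Limits of the results

Theorem 1 cannot hold for all measures in Theorem 2. If $d\mu=\omega(x_1)\,dx$, then $u=\text{const}+\int_0^{x_1}\omega^{-1/(p-1)}$ is a stationary solution. For the Muckenhoupt weights $\omega=|x_1|^\vartheta$, $0<\vartheta<p-1$, it is not Lipschitz. Among densities $\omega(x_1)$ bounded above and away from zero, the same formula shows that local Hölder continuity of $\omega$ is necessary for Hölder continuity of all gradients.

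Our exponent $\alpha$ is not explicit, and it must tend to zero as $p\to1$. Indeed, let $1<p<2$ and let $U$ solve $(U')^{p-1}=1+|U|^{p-2}U$ with $U(0)=0$. Then $U(x_1+t)$ solves (1.2) with $\omega=a=1$ near the origin, and its gradient is no better than $C^{p-1}$.

### Method and credits

Section 3 contains the main idea. We show that

$$u_+(x,t)\,u_-(y,t)\le C|x-y|^2,$$

and we use the equality case to show that blow-ups at zeros are linear. The product plays the role of the Alt–Caffarelli–Friedman functional [ACF]. We estimate it by the Ishii–Lions doubling of variables [IL], which was used for positive solutions in [LPS]. The product is the right quantity because the equation for $\log|u|$ involves only derivatives of $\log|u|$.

Section 4 treats solutions close to a plane by a blow-up argument in the style of [Ev]. Section 5 combines the degenerate/non-degenerate alternative of [DF] with a compactness argument as in [Ca]. Section 6 proves Theorem 2 by adapting the Chen–DiBenedetto argument presented in [DB, Chapter IV] and [KLSU].

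## 2. Preliminaries

In Sections 2–5 we let $q\in\{p,2\}$, $\beta(s)=|s|^{q-2}s$ and $Q_r=B_r\times(-r^q,0]$, and we study

$$\omega\,\partial_t\beta(u)=\operatorname{div}(aA(\nabla u)).\tag{2.1}$$

The case $q=2$ is auxiliary. Compact subsets of a cylinder may meet its top. Constants depend only on $n,p,\sigma$ unless stated otherwise. Affine functions are functions of $x$ only.

Let $\mathcal S_q(\kappa)$ be the set of bounded weak solutions of (2.1) in $Q_1$ with coefficients satisfying

$$\omega(0)=a(0,0)=1,\quad|\omega(x)-\omega(y)|\le\kappa|x-y|^\sigma,\quad|a(x,t)-a(y,s)|\le\kappa(|x-y|+|t-s|)^\sigma.$$

Put

$$u^{[r,\lambda]}(x,t)=\frac{u(rx,\lambda^{q-p}r^qt)}{\lambda r},\qquad u^{[r]}=u^{[r,1]}.$$

If $u\in\mathcal S_q(\kappa)$ and $\lambda^{q-p}r^q\le r\le1$, then $u^{[r,\lambda]}\in\mathcal S_q(\kappa r^\sigma)$. The class $\mathcal S_p(\kappa)$ is invariant under multiplication by constants, and $\mathcal S_2(\kappa)$ under addition of constants.

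Besides classical linear theory [Li], we use three known results.

**(H)** Let $\mathcal A(x,t,\xi)\cdot\xi\ge c_0|\xi|^p$ and $|\mathcal A(x,t,\xi)|\le c_1|\xi|^{p-1}$. Weak solutions of $\partial_t\beta(u)=\operatorname{div}\mathcal A(x,t,\nabla u)$ with $|u|\le L$ are Hölder continuous on compact subsets. The estimate depends only on $n,p,c_0,c_1,L$ and the distance to the parabolic boundary. See [BDL, Theorem 1.1] for $q=p$ and [DB, Chapters III and IV] for $q=2$.

**(G)** If $a$ is Hölder continuous and lies between positive constants, then bounded weak solutions of $u_t=\operatorname{div}(aA(\nabla u))$ have a locally Hölder continuous gradient, for every $p>1$ [BDGLS1, Theorem 1.1].

**(P)** Let $q=p$ and $\omega=a=1$. A non-negative solution in $B\times(t_1,t_2]$, with $B$ a ball, that vanishes at $(x_0,t_0)$ vanishes in $B\times(t_1,t_0]$. This follows from Harnack's inequality [Tr, KK] and is stated in [BDGLS2, Proposition 2.4].

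We also use the usual chain rule (cf. [AL]). Suppose $u$ is bounded, $\nabla u\in L^p_{\rm loc}$, $F\in L^{p'}_{\rm loc}$, and $\iint(\beta(u)\zeta_t-F\cdot\nabla\zeta)\,d\mu\,dt=0$ for all test functions. If $\varphi$ is Lipschitz and monotone and $b'=\beta'\varphi$, then

$$\iint\big(b(u)\zeta_t-F\cdot\nabla(\varphi(u)\zeta)\big)\,d\mu\,dt=0.\tag{2.2}$$

To see this, test the forward and backward Steklov averages of the equation with $\varphi(u)\zeta$, where $\zeta\ge0$. For increasing $\varphi$, the inequalities

$$\varphi(s)(\beta(s')-\beta(s))\le b(s')-b(s)\le\varphi(s')(\beta(s')-\beta(s))$$

give the two halves of (2.2).

**Lemma 2.1.** *There is $\kappa_0\in(0,1/4]$ such that the functions $u\in\mathcal S_q(\kappa_0)$ with $|u|\le L$ are uniformly Hölder continuous on each compact subset of $Q_1$. If $u_j\in\mathcal S_q(\kappa_j)$, $|u_j|\le L$ and $\kappa_j\to0$, then a subsequence converges locally uniformly to some $h\in\mathcal S_q(0)$.*

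*Proof.* We remove $\omega$ by a change of variables, as in [DM]. The map $\phi\mapsto\det(I+D^2\phi)$, from $C^{2,\sigma}(\overline B_1)$ with zero boundary values to $C^\sigma(\overline B_1)$, has the invertible derivative $\Delta$ at $0$. So for small $\kappa_0$ the inverse function theorem gives $\Psi=x+\nabla\phi$ with $\det D\Psi=\omega$ and $|D\Psi-I|\le1/2$.

This $\Psi$ is a bi-Lipschitz $C^1$ diffeomorphism onto its image. The function $u(\Psi^{-1}(\cdot),t)$ solves an equation as in (H), with $\mathcal A=\frac a\omega D\Psi\,A(D\Psi^T\xi)$. This proves the first assertion.

For the second, (2.2) with $\varphi(s)=s$ and $b(s)=\frac{q-1}q|s|^q$ bounds $\nabla u_j$ in $L^p_{\rm loc}$. Along a subsequence, $u_j\to h$ locally uniformly, $\nabla u_j\rightharpoonup\nabla h$ and $a_jA(\nabla u_j)\rightharpoonup F$, with $\partial_t\beta(h)=\operatorname{div}F$. Comparing (2.2) for $u_j$ and for $h$ gives

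$$\iint a_jA(\nabla u_j)\cdot\nabla u_j\,\zeta\to\iint F\cdot\nabla h\,\zeta.$$

Minty's monotonicity argument yields $F=A(\nabla h)$. ∎

## 3. A two-point maximum principle

Until Proposition 3.6 we take $q=p$ and $\omega=a=1$. For $\xi\ne0$ let

$$S(\xi)=\big(DA(\xi)/(p-1)\big)^{1/2}.$$

This positive definite matrix is smooth, even, and homogeneous of degree $(p-2)/2$ in $\xi$. It satisfies $S(\xi)\xi=|\xi|^{(p-2)/2}\xi$.

Near a point where $u\ne0$, the function $w=|u|^{p-1}$ solves $w_t=\operatorname{div}((p-1)^{1-p}w^{2-p}A(\nabla w))$. By (H) and (G), $\nabla u$ is Hölder continuous there. The function $v=\log|u|$ solves $v_t=\frac1{p-1}\operatorname{div}A(\nabla v)+|\nabla v|^p$.

If also $\nabla u\ne0$ at the point, this equation is uniformly parabolic nearby. Difference quotients and Schauder estimates then show that $v$ is smooth in a backward neighbourhood, including its top, and

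$$v_t=\operatorname{tr}\big(S(\nabla v)^2D^2v\big)+|\nabla v|^p.\tag{3.1}$$

Define

$$W(x,y,t)=2\sqrt{u_+(x,t)\,u_-(y,t)},\qquad\Lambda_u(r)=\sup_{\substack{x\ne y\in B_r\\-r^p<t\le0}}\frac{W(x,y,t)}{|x-y|}.$$

Note that $W\le|u(x,t)-u(y,t)|$ and $\Lambda_{u^{[r]}}(R)=\Lambda_u(rR)$. We compare $W$ with

$$\Phi(x,y,t)=\phi(|x-y|)+k\big(|x-x_0|^2+t_0-t\big),\qquad k>0.$$

**Lemma 3.1.** *Suppose $W-\Phi$ has a positive local maximum, relative to times $t\le\bar t$, at $(\bar x,\bar y,\bar t)$, where $\bar t\le t_0$ and $s=|\bar x-\bar y|>0$. Suppose $\phi$ is $C^2$ near $s$ and*

$$\phi(s)\ge s/2,\qquad\tfrac12\le\phi'(s)\le1,\qquad\phi''(s)\le0,\qquad k|\bar x-x_0|\le\tfrac18.$$

*Then, at this point,*

$$-\phi''(s)\le Ck\big(W^{p-2}+W/s\big).$$

*Proof.* Put

$$e=\frac{\bar x-\bar y}s,\qquad b=2k(\bar x-x_0),\qquad P_1=\phi'(s)e+b,\qquad P_2=\phi'(s)e.$$

Then $|b|\le1/4$. Positivity of the maximum gives $W\ge s/2$ and $|b|^2\le4kW$.

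Add the maximum value to $\Phi$. Then $v(x,t)+v(y,t)\le2\log(\Phi/2)$ in a backward neighbourhood, with equality at the point. Hence

$$\nabla v(\bar x)=2P_1/W,\qquad\nabla v(\bar y)=-2P_2/W.$$

Both gradients are non-zero, so $v$ is smooth near both points. Moreover,

$$v_t(\bar x)+v_t(\bar y)\ge-\frac{2k}W,\qquad\begin{pmatrix}D^2v(\bar x)&0\\0&D^2v(\bar y)\end{pmatrix}\le\frac2WD^2\Phi-\frac2{W^2}\nabla\Phi\otimes\nabla\Phi.$$

Complete $e_1=e$ to an orthonormal basis. We evaluate the matrix inequality on

$$Z_1=(S(P_1)e,-S(P_2)e),\qquad Z_i=(S(P_1)e_i,S(P_2)e_i)\quad(i\ge2),$$

and sum over $i$. Let $\tilde P_j=S(P_j)P_j$, so that $|\tilde P_j|^2=|P_j|^p$. Since $\nabla\Phi=(P_1,-P_2)$ and $\tilde P_2$ is parallel to $e$,

$$\sum_i(\nabla\Phi\cdot Z_i)^2=|\tilde P_1+\tilde P_2|^2.$$

Thus (3.1) gives

$$-\frac{2k}W\Big(\frac W2\Big)^{p-2}\le\frac2W\sum_iD^2\Phi[Z_i,Z_i]+\frac{4|\tilde P_1|^2+4|\tilde P_2|^2-2|\tilde P_1+\tilde P_2|^2}{W^2}.\tag{3.2}$$

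The last numerator equals $2|\tilde P_1-\tilde P_2|^2$, which is at most $C|b|^2$.

For $Z=(X,Y)$, with $\perp$ denoting projection onto $e^\perp$,

$$D^2\Phi[Z,Z]=\phi''\,((X-Y)\cdot e)^2+\frac{\phi'}s|(X-Y)^\perp|^2+2k|X|^2.$$

For $Z_1$ we have $(X-Y)\cdot e\ge S(P_2)e\cdot e\ge c$. For every $Z_i$ we have $|(X-Y)^\perp|\le|S(P_1)-S(P_2)|\le C|b|$. Multiplying (3.2) by $W/2$, we obtain

$$-k(W/2)^{p-2}\le c\phi''+C|b|^2/s+Ck+C|b|^2/W\le c\phi''+CkW/s.\qquad∎$$

Fix $\gamma\in(0,\min\{1,p-1\}]$ no larger than the Hölder exponent in (H). Then

$$W^{p-2}\le Cs^{\gamma-1}\quad\text{if }0<s\le1\text{ and }s/2\le W\le1.\tag{3.3}$$

For $(x_0,t_0)\in Q_{1/2}$ and $\eta\le1/8$ let

$$\mathcal K_\eta=\{(x,y,t):t\le t_0,\ |x-x_0|^2+t_0-t\le\tfrac1{16},\ |x-y|\le\eta\}.$$

**Lemma 3.2.** *If $u\in\mathcal S_p(0)$, then $\Lambda_u(1/2)\le C\sup_{Q_1}|u|$.*

*Proof.* By homogeneity it suffices to find $\varepsilon\le1/64$ such that $|u|\le\varepsilon$ implies $\Lambda_u(1/2)\le1$. Take $\phi(s)=s-\frac14s^{1+\gamma}$ and $k=32\varepsilon$.

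Suppose the maximum of $W-\Phi$ on $\mathcal K_{1/8}$ is positive. Since $W\le2\varepsilon$ and $W(x,x,t)=0$, the maximum point has $0<s<1/8$ and $|x-x_0|^2+t_0-t<1/16$. So Lemma 3.1 applies. By (H), $W\le Cs^\gamma$. With (3.3) we get

$$\tfrac\gamma4s^{\gamma-1}\le C\varepsilon s^{\gamma-1},$$

which is false for small $\varepsilon$. Hence $W(x_0,y,t_0)\le|x_0-y|$ when $|x_0-y|\le1/8$. For larger distances this follows from $W\le2\varepsilon$. ∎

The next lemma transfers a strict inequality at one fixed distance to all smaller distances.

**Lemma 3.3.** *There is $\eta\in(0,1/64]$ with the following property. Let $u\in\mathcal S_p(0)$ and $0<\delta\le1/2$. If $\Lambda_u(1)\le1$, and $W\le(1-\delta)\eta$ whenever $|x-y|=\eta$, then $\Lambda_u(\eta/2)\le1-\delta/2$.*

*Proof.* Let $(x_0,t_0)\in Q_{\eta/2}$, and take

$$\phi(s)=(1-\tfrac\delta2)s-\tfrac\delta4\eta^{-\gamma}s^{1+\gamma},\qquad k=16\delta\eta.$$

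On $[0,\eta]$ we have $1-\delta\le\phi'\le1$. Thus $W-\phi(|x-y|)\le\delta\eta$ on $\mathcal K_\eta$, and $W\le\phi(\eta)$ when $|x-y|=\eta$.

At a positive maximum of $W-\Phi$ on $\mathcal K_\eta$, Lemma 3.1 therefore applies, with $s/2\le W\le s$. It gives

$$\tfrac{\gamma\delta}4\eta^{-\gamma}s^{\gamma-1}\le C\delta\eta\,s^{\gamma-1}.$$

This is false if $\eta$ is small, independently of $\delta$. Hence $W(x_0,y,t_0)\le(1-\delta/2)|x_0-y|$ for $|x_0-y|\le\eta$. ∎

**Lemma 3.4 (equality case).** *Let $u$ be a solution on $\mathbb R^n\times(-\infty,0]$ with $W\le|x-y|$ everywhere. Suppose equality holds at $(x_0,y_0,t_0)$ with $x_0\ne y_0$. Then, for $t\le t_0$, $u$ is an affine function independent of $t$.*

*Proof.* Choose coordinates so that $x_0\in\{x_n>0\}$ and $y_0=x_0^*$, where $*$ is reflection in $\{x_n=0\}$. Let $\lambda=u(x_0,t_0)/(x_0)_n>0$, and set

$$\mathcal C=\{(x,t):x_n>0,\ t\le t_0,\ u(x,t)=\lambda x_n,\ u(x^*,t)=-x_n/\lambda\}.$$

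Then $(x_0,t_0)\in\mathcal C$. We claim that $\mathcal C$ contains a backward neighbourhood of each of its points $(\bar x,\bar t)$. Constants in this proof may depend on $u$ and on that point.

Near $(\bar x,\bar t)$ define

$$h_1(x,t)=\log\frac{u(x,t)}{x_n},\qquad h_2(x,t)=\log\frac{-u(x^*,t)}{x_n}.$$

Since $|x-y^*|^2=|x-y|^2+4x_ny_n$, the hypothesis gives

$$h_1(x,t)+h_2(y,t)\le\log\Big(1+\frac{|x-y|^2}{4x_ny_n}\Big)\le C_0|x-y|^2,\tag{3.4}$$

with equality at $x=y=\bar x$, $t=\bar t$. So $\nabla h_i(\bar x,\bar t)=0$. Consequently $\nabla u\ne0$ at $(\bar x,\bar t)$ and $(\bar x^*,\bar t)$, and both $h_i$ are smooth in a backward neighbourhood. By (3.1), both solve

$$h_t=\operatorname{tr}\big(M(x,\nabla h)D^2h\big)+G(x,\nabla h),$$

where

$$M(x,\xi)=S(\xi+e_n/x_n)^2,\qquad G(x,\xi)=|\xi+e_n/x_n|^p-M_{nn}(x,\xi)/x_n^2.$$

These functions are smooth near $(\bar x,0)$, and $G(x,0)=0$.

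Fix $K\ge4C_0+1$ with $K\ge\sup|D^2h_1|+\sup|D^2h_2|$ on a small backward neighbourhood. The implicit function theorem gives a smooth $d=d(x,t)$ with $d(\bar x,\bar t)=0$ and

$$2Kd=\xi_1-\xi_2,\qquad\xi_1=\nabla h_1(x+d,t),\quad\xi_2=\nabla h_2(x-d,t).$$

Put

$$z(x,t)=K|d|^2-h_1(x+d,t)-h_2(x-d,t).$$

By (3.4), $z\ge|d|^2$ and $z(\bar x,\bar t)=0$. Let $H_i,M_i,G_i$ be the values of $D^2h_i,M,G$ at the two shifted points. Differentiation gives

$$z_t=-\partial_th_1-\partial_th_2,\qquad\nabla z=-\xi_1-\xi_2,$$

$$-D^2z=H_1+H_2+(H_1-H_2)(2KI-H_1-H_2)^{-1}(H_1-H_2).$$

With $\bar M=(M_1+M_2)/2$ it follows that

$$z_t-\operatorname{tr}(\bar MD^2z)\ge c|H_1-H_2|^2-\tfrac12\operatorname{tr}\big((M_1-M_2)(H_1-H_2)\big)-G_1-G_2.$$

The arguments of $M_i$ and $G_i$ are $(x\pm d,-\frac12\nabla z\pm Kd)$. Hence $|M_1-M_2|\le C|d|$ and

$$G_1+G_2=2G(x,-\tfrac12\nabla z)+O(|d|^2)=O(|\nabla z|+|d|^2).$$

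Young's inequality and $|d|^2\le z$ now give

$$z_t-\operatorname{tr}(\bar MD^2z)\ge-C(z+|\nabla z|).$$

By the linear strong maximum principle, $z=0$ in a backward cylinder. There $d=0$ and $\xi_1=\xi_2=0$. Thus $\nabla h_i=0$, and the equation gives $\partial_th_i=0$. This proves the claim.

Each time slice of $\mathcal C$ is now open and closed in the half-space, so it is empty or full. The set of times with a full slice is closed and contains a left neighbourhood of each of its points. It is therefore $(-\infty,t_0]$.

So $u=\lambda(x_n)_+-\lambda^{-1}(x_n)_-$ for $t\le t_0$. This function is stationary, so $\operatorname{div}A(\nabla u)=0$, which forces $\lambda=1$. ∎

At a zero, the product controls each phase separately.

**Lemma 3.5.** *There is $K_0$ such that every $u\in\mathcal S_p(0)$ with $u(0,0)=0$ satisfies*

$$\sup_{Q_{1/2}}|u|\le\max\Big\{\tfrac14\sup_{Q_1}|u|,\ K_0\Lambda_u(1)\Big\}.$$

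*Proof.* Otherwise there are such solutions $u_j$ with $\sup_{Q_1}|u_j|=1$, $\sup_{Q_{1/2}}|u_j|>1/4$ and $\Lambda_{u_j}(1)\to0$. Lemma 2.1 gives a limit $h\not\equiv0$ with $h(0,0)=0$ such that no slice $h(\cdot,t)$ takes both signs. After a change of sign, $h(x_1,t_1)>0$ at some point with $t_1<0$.

Let $T\le0$ be maximal with $h(x_1,\cdot)>0$ on $[t_1,T)$. Then $h\ge0$ on $B_1\times[t_1,T]$, so (P) gives $h(\cdot,T)>0$. Maximality forces $T=0$, contradicting $h(0,0)=0$. ∎

**Proposition 3.6.** *Let $q\in\{p,2\}$, $h\in\mathcal S_q(0)$ and $h(0,0)=0$. There are $r_i\to0$ and $\xi\in\mathbb R^n$ such that $h^{[r_i]}\to\xi\cdot x$ locally uniformly in $\mathbb R^n\times(-\infty,0]$.*

*Proof.* Let $q=2$. By (G), $\nabla h^{[r]}\to\xi:=\nabla h(0,0)$ locally uniformly. For $\chi\in C_c^\infty(\mathbb R^n)$ with integral one,

$$\frac d{dt}\int h^{[r]}\chi=-\int\big(A(\nabla h^{[r]})-A(\xi)\big)\cdot\nabla\chi\to0$$

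locally uniformly in $t$. Together with $h^{[r]}(0,0)=0$, this proves the assertion.

Let $q=p$. The function $\Lambda=\Lambda_h$ is non-decreasing, and $\lambda=\Lambda(0+)$ is finite by Lemma 3.2. Put $N(r)=r^{-1}\sup_{Q_r}|h|$. Lemma 3.5 gives

$$N(r/2)\le\max\{N(r)/2,\ 2K_0\Lambda(r)\},$$

so $\limsup_{r\to0}N(r)\le4K_0\lambda$. If $\lambda=0$, take $\xi=0$.

Otherwise normalize $\lambda=1$. By Lemma 2.1 and a diagonal argument, some sequence $h^{[r_i]}$ converges locally uniformly to a solution $h_0$ on $\mathbb R^n\times(-\infty,0]$. Its two-point function satisfies $W\le|x-y|$.

Fix $R>0$. We claim that equality holds somewhere on the compact set

$$x,y\in\overline B_R,\qquad|x-y|=\eta R,\qquad-R^p\le t\le0.$$

If not, there is $\delta\in(0,1/2]$ such that Lemma 3.3 applies to $h^{[r_iR]}/\Lambda(r_iR)$ for all large $i$; here we use $\Lambda\ge1$. Then

$$1\le\Lambda(\eta r_iR/2)\le(1-\delta/2)\Lambda(r_iR)\to1-\delta/2,$$

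a contradiction.

By Lemma 3.4, $h_0$ is a time-independent affine function for $t\le-R^p$. Let $R\to0$ and use $h_0(0,0)=0$. ∎

## 4. Solutions close to a plane

Here $q\in\{p,2\}$. Put $V(X)=(1+|X|)^{p-2}|X|^2$. For $1/4\le|\xi|\le4$ we have the standard inequalities

$$\begin{gathered}(A(\xi+X)-A(\xi))\cdot X\ge cV(X),\qquad|A(\xi+X)-A(\xi)|\le CV(X)/|X|,\\|A(\xi+X)-A(\xi)-DA(\xi)X|\le CV(X).\end{gathered}\tag{4.1}$$

Let $k=\max\{2,p\}$. For $s>0$, $0\le\tau\le2$, $0\le\chi\le1$ and $0<\varepsilon<1$,

$$\tau s\le\varepsilon V(s)+C_\varepsilon\tau^2,\qquad\chi^{k-1}\tau\,V(s)/s\le\varepsilon\chi^kV(s)+C_\varepsilon\tau^2.\tag{4.2}$$

The first is Young's inequality, applied separately for $s\le1$ and $s>1$. The second is clear if $\tau\le\varepsilon\chi s$; otherwise use $V(s)/s\le(\varepsilon\chi)^{1-k}V(\tau)/\tau$.

For affine $\ell$ define

$$E(u,\ell)^2=\iint_{Q_1}\big(V(\nabla u-\nabla\ell)+|u-\ell|^2\big).$$

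**Lemma 4.1.** *Let $u\in\mathcal S_q(\kappa)$ with $\kappa\le\kappa_0$. If $1/4\le|\nabla\ell|\le4$, $|\ell(0)|\le2$ and $|u-\ell|\le1$, then*

$$E(u^{[1/2]},\ell^{[1/2]})^2\le C\iint_{Q_1}(1+|\ell|^{q-2})|u-\ell|^2+C\kappa^2.$$

*Proof.* Put $f=u-\ell$, $\xi=\nabla\ell$, and

$$g=\tfrac{q-1}q|u|^q-\beta(u)\ell+\tfrac1q|\ell|^q=\int_\ell^u\beta'(s)(s-\ell)\,ds.$$

Then $0\le g\le(\beta(u)-\beta(\ell))f\le C(1+|\ell|^{q-2})f^2$.

Let $0\le\chi\le1$ be a cutoff equal to $1$ on $Q_{1/2}$ and vanishing near the parabolic boundary of $Q_1$. Use (2.2) with $\varphi(s)=s$ and subtract the equation tested with $\ell\zeta$. Since $g\ge0$, the term at the top time can be dropped, and

$$\iint\big(aA(\nabla u)-A(\xi)\big)\cdot\nabla(f\chi^k)\le\iint\omega g\,\partial_t\chi^k.$$

Write the first factor as $a(A(\nabla u)-A(\xi))+(a-1)A(\xi)$. By (4.1),

$$\iint V(\nabla f)\chi^k\le C\iint\Big(\chi^{k-1}|f|\frac{V(\nabla f)}{|\nabla f|}+\kappa|\nabla f|\chi^k+\kappa|f|+g\Big).$$

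Apply (4.2) and absorb the gradient terms. ∎

The linearization of (2.1) at a plane degenerates on the zero set of the plane. We need the following estimate for it.

**Lemma 4.2.** *Let $m=c_0|x_n|^{q-2}$ with $L^{-1}\le c_0\le L$. Suppose $\|w\|_{L^2(Q_{3/4})}+\|\nabla w\|_{L^2(Q_{3/4})}\le L$ and, in distributions,*

$$\partial_t(mw)=\sum_{i<n}\partial_i^2w+(p-1)\partial_n^2w.\tag{4.3}$$

*Then there is an affine $P$ with $|\nabla P|\le C$ and $|w-P|\le Cr^{\min\{2,q\}}$ a.e. in $Q_r$ for all $r\le r_0$. Here $C$ and $r_0>0$ depend only on $n,p,L$.*

*Proof.* Let $K_r=(-r,r)^n\times(-r,0)$ and $\|f\|_r^2=\iint_{K_r}(f^2+|\nabla f|^2)$. Fix $r_0$ with $K_{3r_0}\subset Q_{3/4}$, and consider radii $r_0\le r<s\le2r_0$.

Call derivatives in $x'=(x_1,\dots,x_{n-1})$ and $t$ *tangential*. Mollify in $x'$, and one-sidedly in $t$. We may then assume that every tangential derivative $f$ of $w$ has $\|f\|_{2r_0}<\infty$ and solves (4.3). The bounds below do not depend on the mollification.

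Testing with $f$ times a squared cutoff gives

$$\|f\|_r^2\le C(s-r)^{-2}\iint_{K_s}(1+m)f^2.$$

The one-dimensional Sobolev inequality gives $\sup_{x_n}\iint f^2\,dx'dt\le C\|f\|_s^2$. Splitting at $|x_n|=d<1$, we get

$$\iint_{K_s}(1+m)f^2\le C(d+d^{q-1})\|f\|_s^2+Cd^{-|q-2|}\iint_{K_s}\min\{1,m\}f^2.$$

Choosing $d$ as a small multiple of a power of $s-r$ yields, for some $N$,

$$\|f\|_r^2\le\tfrac14\|f\|_s^2+C(s-r)^{-N}\iint_{K_s}\min\{1,m\}f^2.\tag{4.4}$$

Let $g$ be $w$ or a tangential derivative of $w$. If $f=\partial_ig$ with $i<n$, the last integral is at most $\|g\|_s^2$. If $f=g_t$, testing the equation for $g$ with $f$ times a spatial cutoff gives

$$\iint_{K_{(r+s)/2}}mf^2\le C(s-r)^{-1}\|g\|_s\|f\|_s,$$

and we use (4.4) with $(r+s)/2$ in place of $s$. In both cases,

$$\|f\|_r^2\le\tfrac12\|f\|_s^2+C(s-r)^{-N'}\|g\|_s^2.$$

The standard iteration lemma [Gi, Lemma 6.1] removes the first term on the right. By induction, every tangential derivative is bounded in $\|\cdot\|_{r_0}$. Sobolev's inequality in $x_n$ and in $(x',t)$ then bounds each of them in $L^\infty(K_{r_0})$.

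The equation now gives $|\partial_n^2g|\le C(1+|x_n|^{q-2})$. This is integrable in $x_n$, so $\partial_ng$ is bounded too. In particular $w_t$, $\nabla w$ and $\nabla\partial_iw$ for $i<n$ are bounded, and $\nabla w$ is Hölder continuous in $x$ with exponent $\min\{1,q-1\}$. Take $P=w(0,0)+\nabla w(0,0)\cdot x$. ∎

**Lemma 4.3.** *Let $\nu=\frac12\min\{\sigma,q-1\}$. There are $\theta,\varepsilon_0\in(0,1/4)$ and $C_*$ with the following property. Suppose $0<\varepsilon\le\varepsilon_0$, $u\in\mathcal S_q(\varepsilon_0\varepsilon)$, and*

$$|u(0,0)|\le\varepsilon_0,\qquad\tfrac12\le|\nabla\ell|\le2,\qquad|u-\ell|\le1,\qquad E(u,\ell)\le\varepsilon.$$

*Then there is an affine $\ell'$ with*

$$|\nabla\ell'-\nabla\ell|\le C_*\varepsilon,\qquad|u^{[\theta]}-\ell'|\le1\text{ in }Q_1,\qquad E(u^{[\theta]},\ell')\le\theta^\nu\varepsilon.$$

*Proof.* The constants $\theta$ and $C_*$ are fixed in Step 3, independently of the sequence below. Suppose the assertion fails for $\varepsilon_0=1/j$, with data $u_j,\ell_j,\varepsilon_j$. Put $f_j=u_j-\ell_j$ and $w_j=f_j/\varepsilon_j$.

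By Lemma 2.1, after passing to a subsequence, $u_j$ and $\ell_j$ converge locally uniformly to the same affine function, which vanishes at $0$. After a rotation it is $\lambda x_n$, with $1/2\le\lambda\le2$.

*Step 1: weak limits.* We have $\|w_j\|_{L^2}\le1$. On $\{|\nabla f_j|\le1\}$, $\nabla w_j$ is bounded in $L^2$. On the complement its $L^1$ norm is at most $C\varepsilon_j$. So along a subsequence $w_j\rightharpoonup w$ in $L^2$, with $\|w\|_{L^2}+\|\nabla w\|_{L^2}\le C$.

The equation reads $\partial_t(m_jw_j)=\operatorname{div}F_j$, where

$$m_j=\omega_j\int_0^1\beta'(\ell_j+sf_j)\,ds,\qquad F_j=\frac{a_jA(\nabla u_j)-A(\nabla\ell_j)}{\varepsilon_j}.$$

By (4.1) and $|a_j-1|\le2\varepsilon_j/j$, we have $F_j-DA(\nabla\ell_j)\nabla w_j\to0$ in $L^1$. Thus $F_j$ is bounded in $L^1$ and tends to $DA(\lambda e_n)\nabla w$ in distributions.

Also $0\le m_j\le C(1+|\ell_j|^{q-2})$, and $m_j\to m:=(q-1)|\lambda x_n|^{q-2}$ locally uniformly off $\{x_n=0\}$.

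*Step 2: strong convergence.* By (4.2), $\iint|\nabla(w_j^2)|\le C$. The trace inequality for $W^{1,1}$ on hyperplanes therefore gives

$$\iint_{Q_{3/4}\cap\{|\tilde\ell|<d\}}(1+|\tilde\ell|^{q-2})(1+w_j^2)\le C(d+d^{q-1})\tag{4.5}$$

for every affine $\tilde\ell$ with $|\nabla\tilde\ell|\ge1/4$.

Write $\tau_yf=f(\cdot+y,\cdot)-f$. We have

$$|\tau_yf_j|^2\le2|y|\int_0^1|\tau_{sy}f_j|\,|\nabla f_j(\cdot+sy,\cdot)|\,ds.$$

With (4.2), this gives $\|\tau_yw_j\|_{L^2}^2\le C|y|$ on compact subsets, for small $y$.

Let $K\subset Q_1\setminus\{x_n=0\}$ be a compact cylinder, and let $\varrho_d$ be a spatial mollifier of small radius $d$. The time derivative of $(m_jw_j)*\varrho_d$ is bounded in $L^1_tL^\infty_x$. So for fixed $d$ these functions are bounded in $L^\infty(K)\cap W^{1,1}(K)$, hence precompact in $L^2(K)$. The translation estimate gives

$$\limsup_j\|(m_jw_j)*\varrho_d-mw_j\|_{L^2(K)}\le C_Kd^{1/2}.$$

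Therefore $w_j\to w$ in $L^2(K)$. With (4.5), it follows that $m_jw_j\to mw$ in $L^1(Q_{3/4})$. So $w$ solves (4.3) in all of $Q_{3/4}$, with $c_0=(q-1)\lambda^{q-p}$.

*Step 3: conclusion.* Take $P$ from Lemma 4.2, let $C_*$ be the bound for $|\nabla P|$ given there, and put $\hat\ell_j=\ell_j+\varepsilon_jP$. Let $2\theta\le r_0$. Both $u_j^{[2\theta]}$ and $\hat\ell_j^{[2\theta]}$ converge uniformly on $Q_1$ to $\lambda x_n$, so Lemma 4.1 applies to them for large $j$. By Step 2, using (4.5) with $\tilde\ell=\hat\ell_j$,

$$\limsup_j\frac{E(u_j^{[\theta]},\hat\ell_j^{[\theta]})^2}{\varepsilon_j^2}\le\frac C{\theta^{n+q+2}}\iint_{Q_{2\theta}}\big(1+|x_n/\theta|^{q-2}\big)|w-P|^2\le C\theta^{2\min\{1,q-1\}}.$$

Fix $\theta$ so that the right side is less than $\theta^{2\nu}$. Then $\ell'=\hat\ell_j^{[\theta]}$ has all three required properties for large $j$, a contradiction. ∎

Define the non-decreasing function

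$$\mathcal D_u(r)=\inf_{\ell\text{ affine}}\ \sup_{B_r}|u(\cdot,0)-\ell|.$$

**Proposition 4.4.** *There are $\varepsilon_*\in(0,\kappa_0]$, $\gamma_1>0$ and $C_1$ with the following property. If $u\in\mathcal S_q(\varepsilon_*)$ and $|u-e\cdot x|\le\varepsilon_*$ in $Q_1$ for a unit vector $e$, then*

$$\mathcal D_u(r)\le C_1r^{1+\gamma_1},\qquad\sup_{Q_r}|u|\le C_1r$$

*for all $r\in(0,1]$ with $r\ge|u(0,0)|$.*

*Proof.* Fix $\varepsilon\le\varepsilon_0$ with $C_*\varepsilon/(1-\theta^\nu)\le1/2$. By Lemma 4.1, $E(u^{[1/2]},e\cdot x)\le C\varepsilon_*$. Choose $\varepsilon_*\le\min\{\kappa_0,\varepsilon_0\varepsilon\}$ so that this is at most $\varepsilon$.

Let $\rho_i=\theta^i/2$. For every $i$ with $|u(0,0)|\le\varepsilon_0\rho_i$, iteration of Lemma 4.3 gives an affine $\ell_i$ with

$$|\nabla\ell_i-e|\le\tfrac12,\qquad|u^{[\rho_i]}-\ell_i|\le1,\qquad E(u^{[\rho_i]},\ell_i)\le\theta^{i\nu}\varepsilon.$$

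In particular $|u^{[\rho_i]}|\le5$. Interpolating between the $L^2$ bound and the Hölder bound of Lemma 2.1 gives

$$\sup_{Q_{1/2}}|u^{[\rho_i]}-\ell_i|\le C\rho_i^{\gamma_1}$$

for some $\gamma_1>0$. If $r\le\varepsilon_0/2$, use the largest $i$ with $r\le\varepsilon_0\rho_i$. For larger $r$ the assertions are trivial. ∎

## 5. Proof of Theorem 1

**Lemma 5.1.** *There is $\delta\in(0,\varepsilon_*]$ with the following property. Let $u\in\mathcal S_q(\delta)$, $|u|\le1$ and $|u(0,0)|\le\delta$. Then there are $r\in[\delta,1/2]$ and $\lambda\in[1/2,1/\delta]$, with $\lambda^{q-p}r^q\le r$, such that one of the following holds in $Q_1$:*

(a) *$\lambda=1/2$ and $|u^{[r,\lambda]}|\le1$;*

(b) *$|u^{[r,\lambda]}-e\cdot x|\le\varepsilon_*$ for some unit vector $e$.*

*Proof.* Suppose $u_j$ is a counterexample for $\delta=1/j$. By Lemma 2.1, a subsequence converges locally uniformly to some $h\in\mathcal S_q(0)$ with $h(0,0)=0$. Take $r_i$ and $\xi$ from Proposition 3.6, and put $\lambda=\max\{1/2,|\xi|\}$. Then $h^{[r_i,\lambda]}\to\xi\cdot x/\lambda$ uniformly in $Q_1$.

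Fix $i$ large, so that in particular $\lambda^{q-p}r_i^q\le r_i\le1/2$. With $r=r_i$, the function $h$ satisfies (a) if $|\xi|<1/2$, and (b) otherwise, in both cases with a positive margin. Hence so does $u_j$ for large $j$, a contradiction. ∎

We now prove that, for some $\alpha\in(0,1)$,

$$\mathcal D_u(r)\le Cr^{1+\alpha}\qquad(0<r\le1)\tag{5.1}$$

for all $u\in\mathcal S_q(\delta)$ with $|u|\le1$. In the auxiliary case $q=2$ we also assume $u(0,0)=0$.

**Step 1: reduction.** Call $u$ *terminal* if $|u(0,0)|>\delta$ or if (b) holds. A non-terminal function satisfies (a). Set $u_0=u$. As long as $u_i$ is not terminal, set $u_{i+1}=u_i^{[r_i,1/2]}$, with $r_i$ given by (a). Then

$$u_i(x,0)=2^iu(R_ix,0)/R_i,\qquad R_i=r_0\cdots r_{i-1}\in[\delta^i,2^{-i}].$$

If $\alpha$ is so small that $\delta^\alpha\ge1/2$, then

$$\mathcal D_u(R_is)\le R_i^{1+\alpha}\mathcal D_{u_i}(s)\qquad(0<s\le1).$$

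Since $\mathcal D_{u_i}\le1$ and $R_{i+1}\ge\delta R_i$, this gives (5.1) on each interval $[R_{i+1},R_i]$. It remains to prove (5.1) for the terminal function, if one is reached.

In case (b), the parameters $r$ and $\lambda$ are bounded above and below. So in that case it suffices to prove (5.1) under the hypotheses of Proposition 4.4.

**Step 2: the case $q=2$.** The condition $u(0,0)=0$ is preserved by the iteration. A terminal function therefore satisfies (b), and Proposition 4.4 gives (5.1).

**Step 3: from (5.1) to the gradient estimate.** Suppose (5.1) is known for a given $q$. Let $u$ solve (2.1) in $Q_1$ under (1.3), with $|u|\le1/2$. For $(x_0,t_0)\in B_{3/4}\times[-3/4,0]$ consider

$$u\Big(x_0+\rho x,\ t_0+\frac{\omega(x_0)}{a(x_0,t_0)}\rho^pt\Big),$$

subtracting $u(x_0,t_0)$ if $q=2$. For small $\rho=\rho(n,p,\sigma,\Gamma)$ this function lies in $\mathcal S_q(\delta)$ and is bounded by $1$.

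By (5.1) and Campanato's characterization, $u(\cdot,t)$ is bounded in $C^{1,\alpha}(\overline B_{5/8})$, uniformly for $t\in[-3/4,0]$. Lemma 2.1, applied to the same rescalings, gives Hölder continuity of $u$ in time with some exponent $\gamma_0$. Difference quotients of length $r\le1/8$ then give

$$|\nabla u(x,t)-\nabla u(x,s)|\le C\big(r^\alpha+r^{-1}|t-s|^{\gamma_0}\big),\qquad x\in B_{1/2}.$$

Take $r=\frac18|t-s|^{\gamma_0/2}$. After decreasing $\alpha$, we obtain

$$\|\nabla u\|_{C^\alpha(B_{1/2}\times[-1/2,0])}\le C(n,p,\sigma,\Gamma).\tag{5.2}$$

In particular, (5.2) is now proved for $q=2$ and every $\sigma$.

**Step 4: the case $q=p$.** First suppose $u\in\mathcal S_p(\kappa_0)$, $|u|\le1$ and $|u(0,0)|\ge c>0$. By Lemma 2.1, $|u|\ge c/2$ in some $Q_\rho$ with $\rho=\rho(c)\le1/2$. There $w=|u|^{p-1}$ solves

$$\omega w_t=\operatorname{div}\big((p-1)^{1-p}a\,w^{2-p}A(\nabla w)\big).$$

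The new coefficient is positive and Hölder continuous, with controlled bounds. Apply (5.2) with $q=2$ to $w(\rho x,\rho^pt)-\frac12$, and return to $u$. This gives

$$\mathcal D_u(r)\le C(c)\,r^{1+\alpha_1}\qquad(0<r\le1)\tag{5.3}$$

for some $\alpha_1>0$. Taking $c=\delta$ settles terminal functions with $|u(0,0)|>\delta$.

Finally, let $u$ satisfy the hypotheses of Proposition 4.4, and put $R=|u(0,0)|$. That proposition gives (5.1) for $r\ge R$. If $0<r<R$, apply (5.3) to $u^{[R]}/C_1$ with $c=1/C_1$. Together with $\mathcal D_u(r)\le\mathcal D_u(R)$, this gives

$$\mathcal D_u(r)\le C\min\{r^{1+\alpha_1}R^{-\alpha_1},\ R^{1+\gamma_1}\}\le Cr^{1+\frac{\alpha_1\gamma_1}{1+\alpha_1+\gamma_1}}.$$

The last step takes the weighted geometric mean in which $R$ cancels.

So (5.1), and hence (5.2), holds for $q=p$. Theorem 1 follows by homogeneity. ∎

## 6. Proof of Theorem 2

Here $q=p\le2$, and constants depend on the data of Theorem 2. The hypotheses on $\mu$ are invariant under translations, dilations and multiplication by constants.

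**Claim.** *There are $\tau,k_*\in(0,1/2)$ such that, if $m\le u\le m+1$ in $Q_2$ with $-1\le m\le0$, then the essential oscillation of $u$ on $B_{1/4}\times(-\tau/4,0)$ is at most $1-k_*/2$.*

The Claim implies the theorem as follows. By scaling and homogeneity, the oscillation decays geometrically along a geometric sequence of cylinders, as long as $u$ takes both signs in them.

Suppose $u$ first has one sign in the cylinder $Q_\rho$ of this sequence. If $\rho<R$, then $\operatorname{ess\,sup}_{Q_\rho}|u|$ is at most the oscillation on the preceding cylinder. So in every case it is at most $C(\rho/R)^\gamma\operatorname{ess\,sup}_{Q_R}|u|$. Inside $Q_\rho$ we apply [KLSU, Theorem 5.11], which is the estimate of Theorem 2 for non-negative solutions, to $u$ or $-u$.

*Proof of the Claim.* Put $z=u-m$ and $\chi=\min\{1,2(1-|x|)_+\}$. Normalize $\mu$ so that $d\pi=\chi^pd\mu$ is a probability measure. By doubling, $\mu(B_1)\le C$.

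Let $\varphi\ge0$ be Lipschitz on $[0,\infty)$, with $\varphi'<0$ on $[0,k)$ and $\varphi=0$ on $[k,\infty)$. Put

$$J(z)=\int_z^\infty\beta'(m+s)\varphi(s)\,ds.$$

For Lipschitz cutoffs $\zeta\ge0$, (2.2) and Young's inequality give

$$\begin{aligned}\frac d{dt}\int J(z)\zeta^pd\mu&+\frac12\int|\varphi'(z)||\nabla z|^p\zeta^pd\mu\\&\le C\int_{\{z<k\}}\frac{\varphi(z)^p}{|\varphi'(z)|^{p-1}}|\nabla\zeta|^pd\mu+\int J(z)|\partial_t\zeta^p|\,d\mu.\end{aligned}\tag{6.1}$$

The first integral is identified with its absolutely continuous representative in $t$.

Let $\Theta=(|m|+k)^{p-2}$. Since $p\le2$, the function $\beta$ is $(p-1)$-Hölder continuous, and

$$\beta'(m+s)\ge c\Theta\quad(0<s<k),\qquad\int_0^{\varepsilon k}\beta'(m+s)\,ds\le C\varepsilon^{p-1}k\Theta\quad(0<\varepsilon\le1).\tag{6.2}$$

*Step 1: propagation in time.* Choose a time $t_0\in(-2\tau,-\tau)$ outside the exceptional null sets for $u$ and $-u$. Replacing $u$ by $-u$ and $m$ by $-m-1$ if necessary, we have $\pi\{z(\cdot,t_0)\ge1/2\}\ge1/2$.

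Use (6.1) with $\varphi=(\frac12-s)_+$ and $\zeta=\chi$. For $0<k_0<1/2$ and a.e. $t\in(-\tau,0)$,

$$J(k_0)\,\pi\{z(\cdot,t)<k_0\}\le\tfrac12J(0)+C\tau.$$

Here $J(0)\ge c$ and $J(0)-J(k_0)\le Ck_0^{p-1}$. We can thus fix $\tau$ and $k_0$ so that

$$\pi\{z(\cdot,t)<k_0\}\le\tfrac34\quad\text{for a.e. }t\in(-\tau,0).\tag{6.3}$$

*Step 2: small sublevel sets at all times.* Let $\psi(t)=\min\{1,2(t+\tau)/\tau\}$ and

$$Y(k)=\operatorname*{ess\,sup}_{-\tau<t<0}\psi(t)^p\,\pi\{z(\cdot,t)<k\}.$$

Given $\nu>0$, we find $k_*\in(0,k_0]$, depending only on $\nu$ and the data, with $Y(k_*)\le2\nu$.

For $k\le k_0$ and $\delta\le1/4$, take $\zeta=\chi\psi$ and

$$\varphi(s)=\big((s+\delta k)^{1-p}-(k+\delta k)^{1-p}\big)_+.$$

Then $\varphi^p\le C|\varphi'|^{p-1}$. Integration by parts gives

$$J(0)\le C\int_0^ks^{p-1}(s+\delta k)^{-p}ds\le C\log(1/\delta).$$

Also $|\varphi'(z)||\nabla z|^p=(p-1)|\nabla f|^p$, where $f=\log_+\frac{k+\delta k}{z+\delta k}$. By (6.3), $\pi\{f\ne0\}\le3/4$. The weighted Poincaré inequality [KLSU, Corollary 2.3] therefore gives $\int f^pd\pi\le C\int|\nabla f|^pd\pi$.

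For $y(t)=\psi^p\int J(z)\,d\pi/J(0)$, inequality (6.1) now yields

$$J(0)\,y'\le C\log\frac1\delta-c\Big(\log\frac1{2\delta}\Big)^p\psi^p\,\pi\{z<\delta k\}.$$

Since $p>1$, we can fix $\delta=\delta(\nu)$ so that $y'\le0$ at a.e. time with $\psi^p\pi\{z<\delta k\}\ge\nu$.

Put $w(\varepsilon)=1-J(\varepsilon k)/J(0)$. At almost all remaining times,

$$y\le w(\delta)\nu+(1-w(\delta))Y(k).$$

Thus $y'\le0$ a.e. where this bound fails. As $y(-\tau)=0$, the bound holds at all times. If $Y(k)\ge2\nu$, it follows that

$$(1-w(\varepsilon))\,Y(\varepsilon k)\le\big(1-\tfrac12w(\delta)\big)Y(k).$$

We have $\varphi\le(\delta k)^{1-p}$ everywhere and $\varphi\ge c(\delta k)^{1-p}$ on $[0,\delta k]$. So (6.2) gives

$$w(\delta)\ge c\delta,\qquad w(\varepsilon)\le C\varepsilon^{p-1}/\delta,$$

uniformly in $m$ and $k$. Fix $\varepsilon=\varepsilon(\delta)$ so that $w(\varepsilon)\le w(\delta)/4$. Then $Y(\varepsilon k)\le(1-c\delta/4)Y(k)$ whenever $Y(k)\ge2\nu$. Finitely many iterations, starting from $k_0$, give $k_*$.

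*Step 3: De Giorgi iteration.* Take $k=k_*$ and $\vartheta=\Theta k^{2-p}\le1$. For $t_1\in[-\tau/4,0]$ define

$$\hat z(x,t)=z(x,t_1+\vartheta t)/k\quad\text{on }B_{1/2}\times(-\tau/4,0).$$

For $1/2\le l\le1$ use (6.1) with $\varphi=(lk-s)_+$. By (6.2),

$$c\Theta(lk-z)_+^2\le J(z)\le C\Theta k^2\mathbf 1_{\{z<lk\}}.$$

Hence, for cutoffs $0\le\zeta\le1$ vanishing on the parabolic boundary,

$$\operatorname*{ess\,sup}_t\int(l-\hat z)_+^2\zeta^pd\mu+\iint|\nabla(l-\hat z)_+|^p\zeta^pd\mu\,dt\le C\iint_{\{\hat z<l\}}\big(|\nabla\zeta|^p+|\zeta_t|\big)d\mu\,dt.$$

Let $l_j=\frac12+2^{-j-1}$. Let $X_j$ be the $d\mu\,dt$-measure of $\{\hat z<l_j\}$ in $B_{l_j/2}\times(-l_j\tau/4,0)$. The Sobolev inequality for $\mu$ holds with some exponent $p^*>p$. Together with Hölder's inequality it gives, for $f=(l_j-\hat z)_+$,

$$\iint(f\zeta)^p(f^2\zeta^p)^{1-p/p^*}d\mu\,dt\le C\Big(\operatorname*{ess\,sup}_t\int f^2\zeta^pd\mu\Big)^{1-p/p^*}\iint|\nabla(f\zeta)|^pd\mu\,dt.$$

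Take $\zeta$ to be a cutoff between the $j$-th and $(j+1)$-th cylinders. Since $f\ge2^{-j-2}$ on $\{\hat z<l_{j+1}\}$, we obtain

$$X_{j+1}\le C^{j+1}X_j^{2-p/p^*},$$

with $C$ independent of $\nu$ and $k$.

By Step 2, $X_0\le2\nu$. Fix $\nu$ so small that the recursion forces $X_j\to0$. Then $z\ge k_*/2$ a.e. in $B_{1/4}\times(t_1-\vartheta\tau/8,t_1)$. Since $t_1\in[-\tau/4,0]$ was arbitrary, the Claim follows. ∎

## References

[ACF] H. W. Alt, L. A. Caffarelli, A. Friedman, *Variational problems with two phases and their free boundaries*, Trans. Amer. Math. Soc. 282 (1984).

[AL] H. W. Alt, S. Luckhaus, *Quasilinear elliptic-parabolic differential equations*, Math. Z. 183 (1983).

[BDGLS1] V. Bögelein, F. Duzaar, U. Gianazza, N. Liao, C. Scheven, *Schauder estimates for parabolic p-Laplace systems*, arXiv:2507.15722.

[BDGLS2] V. Bögelein, F. Duzaar, U. Gianazza, N. Liao, C. Scheven, *Lipschitz bounds and gradient continuity for the Trudinger equation*, arXiv:2611.19266.

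[BDKS] V. Bögelein, F. Duzaar, J. Kinnunen, C. Scheven, *Higher integrability for doubly nonlinear parabolic systems*, J. Math. Pures Appl. 143 (2020).

[BDL] V. Bögelein, F. Duzaar, N. Liao, *On the Hölder regularity of signed solutions to a doubly nonlinear equation*, J. Funct. Anal. 281 (2021), 109173.

[Ca] L. A. Caffarelli, *Interior a priori estimates for solutions of fully non-linear equations*, Ann. of Math. 130 (1989).

[DB] E. DiBenedetto, *Degenerate Parabolic Equations*, Springer, 1993.

[DF] E. DiBenedetto, A. Friedman, *Hölder estimates for nonlinear degenerate parabolic systems*, J. Reine Angew. Math. 357 (1985).

[DM] B. Dacorogna, J. Moser, *On a partial differential equation involving the Jacobian determinant*, Ann. Inst. H. Poincaré Anal. Non Linéaire 7 (1990).

[Ev] L. C. Evans, *Quasiconvexity and partial regularity in the calculus of variations*, Arch. Rational Mech. Anal. 95 (1986).

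[Gi] E. Giusti, *Direct Methods in the Calculus of Variations*, World Scientific, 2003.

[IL] H. Ishii, P.-L. Lions, *Viscosity solutions of fully nonlinear second-order elliptic partial differential equations*, J. Differential Equations 83 (1990).

[KK] J. Kinnunen, T. Kuusi, *Local behaviour of solutions to doubly nonlinear parabolic equations*, Math. Ann. 337 (2007).

[KLSU] T. Kuusi, R. Laleoglu, J. Siljander, J. M. Urbano, *Hölder continuity for Trudinger's equation in measure spaces*, Calc. Var. Partial Differential Equations 45 (2012), 193–229. Numbering refers to the arXiv version.

[KSU] T. Kuusi, J. Siljander, J. M. Urbano, *Local Hölder continuity for doubly nonlinear parabolic equations*, Indiana Univ. Math. J. 61 (2012).

[Li] G. M. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996.

[LPS] P. Lindqvist, M. Parviainen, J. Siltakoski, *Lipschitz continuity and equivalence of positive viscosity and weak solutions to Trudinger's equation*, Math. Ann. 394 (2026).

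[Tr] N. S. Trudinger, *Pointwise estimates and quasilinear parabolic equations*, Comm. Pure Appl. Math. 21 (1968).
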